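\documentclass[a4paper]{article}
\usepackage[top=25truemm,bottom=25truemm,left=20truemm,right=20truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb,indentfirst,titlesec}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Mon}{Mon}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathsf{h}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
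\newtheorem{remark}[theorem]{Remark}
\titleformat{\section}{\large\scshape}{\thesection.}{3pt}{}

\title{\textbf{The Formality of the Goldman--Turaev Lie Bialgebra\\ at Every Semisimple Local System}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Goldman--Turaev Lie bialgebra of a closed surface is known to be formal after completion at the trivial local system. We prove that it is formal at every semisimple local system, compatibly with tensor products and over any field of characteristic zero. Over $\C$, we determine all the formality isomorphisms, and each complex structure singles out one of them. No associator is used. The second Kashiwara--Vergne equation follows instead from a theorem valid in all dimensions: the formality of a compact K\"ahler manifold preserves Reidemeister torsion.
\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification: 17B62, 32Q15, 53D30, 57K20, 58J52.}

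\section{Introduction}
Let $\Sigma$ be a compact oriented surface with fundamental group $\pi$, and $\K$ a field of characteristic zero. Free loops on $\Sigma$, modulo the constant loop, span a Lie bialgebra under the Goldman bracket \cite{goldman} and the Turaev cobracket \cite{turaev}. Its \textit{formality} is the existence of a Hopf algebra isomorphism from the completed group algebra to its associated graded which respects both operations. Alekseev--Kawazumi--Kuno--Naef \cite{akkn} identified this with a higher genus version of the Kashiwara--Vergne (KV) problem and solved it using Drinfeld associators. Other constructions are due to Massuyeau \cite{mas} and Alekseev--Naef \cite{an} in genus $0$, to Hain \cite{hain} by mixed Hodge theory, and to Taniguchi \cite{toyoass} from higher genus associators. On a closed surface, the ambiguity of the solution was determined by Taniguchi \cite{toyo}.

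These results all concern the completion at the augmentation ideal. It sees only unipotent local systems, that is, a formal neighbourhood of one point of the character variety. The Goldman bracket, however, describes the Poisson structure of the whole character variety, and one would like to know whether formality holds at the other points. A semisimple representation $V$ of $\pi$ defines a complete Hopf algebra $\widehat{\K\pi}_V$, dual to the coordinate ring of the relative Malcev completion \cite{hainrel}. The known proofs do not apply to it as they stand: associators are evaluated on logarithms of unipotent monodromies, and a general $V$ underlies no variation of Hodge structure. Our main result is the following.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $\Sigma$ be closed of genus $g\geq 2$, and $V$ any finite-dimensional semisimple representation of $\pi$ over $\K$. The Goldman--Turaev Lie bialgebra is formal at $V$: there is an isomorphism of complete Hopf algebras $\widehat{\K\pi}_V\to\gr\widehat{\K\pi}_V$, with associated graded the identity, which takes the bracket and the cobracket to their associated gradeds. Over $\C$, a complex structure on the pointed surface $\Sigma$ determines such isomorphisms for all $V$ simultaneously.
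\end{theorem*}

Even for trivial $V$ this identifies a specific solution, namely the closed surface quotient of Kawazumi's harmonic Magnus expansion \cite{kawazumi}.

The difficulty lies in the cobracket. It is a non-commutative divergence, so one has to show that a certain Jacobian is trivial; this is the second KV equation. We recognise that Jacobian as a Reidemeister torsion, which makes sense in every dimension. Let $X$ be a compact K\"ahler manifold, $V$ a semisimple complex local system on it, and $\theta\in H^1(X;\End V)$ a class with $\theta^2=0$. Hodge theory provides a deformation $V_t$ of $V$ in the direction $\theta$, and quasi-isomorphisms to the cellular cochain complexes,
\[
\phi_t\colon (H^\bullet(X;V),t\theta)\longrightarrow C^\bullet(X;V_t).
\]
This is the formality of K\"ahler manifolds \cite{dgms,gm,simpson}. We show that it holds in the sense of simple homotopy theory.

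\begin{theorem*}[Theorem \ref{thm:torsion}]
The determinant of $\phi_t$ is $\tau(t)=\tau(0)\exp\big(t\,\ell(\tr\theta)\big)$, where $\ell$ is a linear form on $H^1(X;\C)$ independent of $V$ and $\theta$.
\end{theorem*}

The proof combines the Cheeger--M\"uller theorem, in the form due to Bismut--Zhang \cite{bz}, with one K\"ahler identity. Finally, we extend the main result of \cite{toyo} from the trivial local system to all of them.

\begin{theorem*}[Theorem \ref{thm:aut}]
Over $\C$, the formality isomorphisms at $V$ form a torsor over $\exp(\mathfrak{kv}_V)$, where $\mathfrak{kv}_V$ consists of the positive Hopf derivations of $\widehat{\C\pi}_V$ whose divergence vanishes modulo the constant loop.
\end{theorem*}

Several ideas come from earlier work. The cobracket was factorised through a divergence in \cite{akkn} and, for closed surfaces, in \cite{toyodiv}. The isomorphism of Hopf algebras that we use is that of Goldman--Millson \cite{gm} and Simpson \cite{simpson}; what is new is its compatibility with the cobracket. The relation between loop coproducts and torsion is due to Naef \cite{naef}, and Naef--Safronov \cite{ns} relate torsion to the Duflo function. Deforming a flat connection independently of its adjoint is a device found in Cappell--Miller \cite{cm} and Mnev--Wernli \cite{mw}. We do not treat surfaces with boundary, and we do not settle the conjecture in Section 7 of \cite{toyo}.\\

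\noindent\textbf{Organisation of the paper.} Sections \ref{sec:gt} and \ref{sec:rel} set up the loop operations and the formality problem. Section \ref{sec:torsion} proves the theorem on K\"ahler manifolds and can be read on its own. The isomorphism is constructed in Section \ref{sec:exp} and shown to solve the problem in Section \ref{sec:closed}. Section \ref{sec:aut} describes all the solutions.\\

\noindent\textbf{Conventions.} $\Sigma$ is closed, connected, oriented and of genus $g\geq2$. Representations and local systems have finite rank and are left modules. For complete algebras, tensor products and trace spaces are completed, and maps are continuous.

\section{The Goldman--Turaev Lie Bialgebra}\label{sec:gt}
For an algebra $A$, put $|A|=A/[A,A]$ and $\mathfrak g(A)=|A|/\K|1|$. We write $x\equiv y$ if $x,y\in|A|\otimes|A|$ have the same image in $\mathfrak g(A)^{\otimes2}$.

Let $\Sigma_0$ be the complement of an open disk in $\Sigma$, with the base point $*$ on its boundary. Its fundamental group $\pi_0$ is free on standard generators $c_1,\dots,c_{2g}$, and $\pi$ is the quotient by the boundary loop $\zeta$. We represent free loops on $\Sigma$ by generic curves in $\Sigma_0$.

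\begin{definition}
Let $a$ be such a curve.
\begin{itemize}
\item The \textit{Kawazumi--Kuno action} on a based loop is $\sigma(a)\gamma=\sum_{p\in a\cap\gamma}\mathrm{sign}(p)\,\gamma_{*p}\,a_p\,\gamma_{p*}$, where $a_p$ is $a$ based at $p$. It is a derivation of $\K\pi_0$ killing $\zeta$ \cite{kk}, so it induces one of $\K\pi$.
\item The \textit{Goldman bracket} is $[a,|\gamma|]=|\sigma(a)\gamma|$.
\item The \textit{Turaev cobracket} is $\delta(a)=\sum_p (a'_p\otimes a''_p-a''_p\otimes a'_p)\in\mathfrak g(\K\pi)^{\otimes2}$. Here $p$ runs over the double points of $a$, and $a'_p,a''_p$ are the two loops at $p$, ordered by the orientation.
\end{itemize}
\end{definition}

A $\K\pi$-bimodule $N$ gives a local system by conjugation. Sending a derivation $u\colon\K\pi\to N$ to the cocycle $\gamma\mapsto u(\gamma)\gamma^{-1}$ identifies $H^1(\Sigma;N)$ with derivations modulo inner ones. For derivations $u$ and $v$ with values in $N$ and in the dual bimodule $N^*$, let $\langle u,v\rangle\in\K$ be the Poincar\'e pairing of their classes.

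\begin{lemma}\label{lem:dual}
The overall sign of the pairing can be fixed so that $\langle\sigma(a),v\rangle=v(a)(1)$ for every free loop $a$ and every derivation $v\colon\K\pi\to(\K\pi)^*$.
\end{lemma}
\noindent Proof. The curve $a$ with the flat section $p\mapsto a_p$ is a $1$-cycle with coefficients in $\K\pi$. The cocycle $\gamma\mapsto\sum_p\mathrm{sign}(p)\,\gamma_{*p}a_p\gamma_{*p}^{-1}$ of $\sigma(a)$ is the intersection with this cycle, so it is the Poincar\'e dual. The cocycle of $v$ takes on this cycle the value $(v(a)a^{-1})(a)=v(a)(1)$.\qed

\begin{definition}\label{def:div}
Let $S\subset A$ be a finite-dimensional semisimple subalgebra, and $C$ a bounded complex of bimodules $C_q=A\otimes_SU_q\otimes_SA$ with $\dim U_q<\infty$. Let $u$ be an $S$-linear derivation of $A$, that is, $u(S)=0$.
\begin{itemize}
\item Put $u^\sharp(a\otimes x\otimes b)=u(a)\otimes x\otimes b+a\otimes x\otimes u(b)$. A \textit{lift} of $u$ is a chain map $\tilde u\colon C\to C$ such that $\tilde u-u^\sharp$ is a bimodule map. If $C$ is augmented over $A$, we require $\tilde u$ to cover $u$.
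\item The \textit{divergence} is $\Div_C(\tilde u)=\Str(\tilde u-u^\sharp)\in|A|\otimes|A|$, the alternating sum of the Hattori--Stallings traces over $A\otimes A^{\mathrm{op}}$.
\end{itemize}
\end{definition}

If $C$ is a resolution of $A$, lifts exist and are unique up to a bimodule homotopy, so we may write $\Div_C(u)$. As a commutator of lifts is a lift, we then have
\begin{equation}\label{eq:cocycle}
\Div_C[u,v]=u(\Div_Cv)-v(\Div_Cu).
\end{equation}

Let $P$ be the free bimodule resolution of $\K\pi$ given by the cell decomposition with one vertex, the edges $c_i$ and one $2$-cell; here $S=\K$. Explicitly, $P_0$ and $P_2$ have the generators $e_*$ and $e_\zeta$, and $P_1$ is induced from the bimodule of non-commutative $1$-forms on $\K\pi_0$, with the basis $e_i=(dc_i)c_i^{-1}$. The differential is $\partial(db)=be_*-e_*b$ and $\partial e_\zeta=(d\zeta)\zeta^{-1}$. Thus $\Hom(P,N)$ is the cellular cochain complex $C^\bullet(\Sigma;N)$. The next lemma is a version of the factorisation in \cite{toyodiv}.

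\begin{lemma}\label{lem:div}
We have $\delta(a)\equiv-\Div_P(\sigma(a))$, and $\Div_P(u)\equiv0$ for every inner derivation $u$.
\end{lemma}
\noindent Proof. Write $db=\sum_i(\partial_ib)'\,dc_i\,(\partial_ib)''$ and put $u=\sigma(a)$. Modulo the constant loop, Theorem 5.16 of \cite{akkn} reads $\delta(a)\equiv\sum_i|(\partial_iu(c_i))'|\otimes|(\partial_iu(c_i))''|$. Since $u(\zeta)=0$, a lift is given by $\tilde u(e_*)=\tilde u(e_\zeta)=0$ and $\tilde u(db)=d(ub)$. Its trace on $P_1$ is the above sum minus $\sum_i|1|\otimes|u(c_i)c_i^{-1}|$, which proves the first claim. The derivation $[b,\cdot\,]$ has the lift $x\mapsto bx-xb$, whose divergence is $(2-2g)(|b|\otimes|1|-|1|\otimes|b|)$.\qed

\section{Relative Completions and the Formality Problem}\label{sec:rel}

\begin{definition}
For a semisimple representation $W$ of $\pi$, let $I_W\subset\K\pi$ be its annihilator, and put
\[
B_W=\varprojlim_n\K\pi/I_W^n,\qquad \gr B_W=\prod_{n\geq0}I_W^n/I_W^{n+1}.
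\]
For a semisimple $V$, the representations $V_m=\bigoplus_{i+j\leq m}V^{\otimes i}\otimes (V^*)^{\otimes j}$ are semisimple by Chevalley's theorem. We set $\widehat{\K\pi}_V=\varprojlim_mB_{V_m}$ and $\gr\widehat{\K\pi}_V=\varprojlim_m\gr B_{V_m}$.
\end{definition}

The coproduct of $\K\pi$ induces filtered maps $B_{V_{2m}}\to B_{V_m}\otimes B_{V_m}$, so both limits are complete Hopf algebras. The modules over $\widehat{\K\pi}_V$ are the iterated extensions of direct summands of the $V_m$. For $V=\K$ we recover the usual completion.

\begin{definition}
The Goldman--Turaev Lie bialgebra is \textit{formal at $V$} if the following hold.
\begin{enumerate}[(1)]
\item The bracket and the cobracket extend to each $\mathfrak g(B_{V_m})$ with filtration degree $-2$.
\item There are compatible isomorphisms of filtered algebras $B_{V_m}\to\gr B_{V_m}$, with associated graded the identity, which induce isomorphisms of Lie bialgebras and whose limit is an isomorphism of Hopf algebras.
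\end{enumerate}
This limit is called a \textit{formality isomorphism}.
\end{definition}

The requirement on the two operations amounts to saying that they become homogeneous of degree $-2$.

\begin{lemma}\label{lem:descent}
If formality holds at every semisimple representation over $\C$, then it does so over every $\K$.
\end{lemma}
\noindent Proof. The representation $V$ is defined over a finitely generated subfield $\K_0\subset\K$, which we embed in $\C$. Semisimplicity and condition (1) are unaffected by field extensions in either direction. Given (1), a formality isomorphism is equivalent to its degree operator, namely a derivation and coderivation $E$ of $\widehat{\K\pi}_V$ such that $(E-n)I_{V_m}^n\subset I_{V_m}^{n+1}B_{V_m}$ for all $m,n\geq0$ and
\[
E[a,b]=[Ea,b]+[a,Eb]-2[a,b],\qquad (E\otimes1+1\otimes E)\,\delta=\delta\,(E-2).
\]
Indeed, such an $E$ is diagonalisable on each $\K\pi/I_{V_m}^n$, and its eigenspaces split the filtration. All these conditions are affine-linear in $E$ and defined over $\K_0$. Composing a complex solution with a $\K_0$-linear retraction $\C\to\K_0$ on coefficients therefore gives a solution over $\K_0$, which we extend to $\K$.\qed

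\section{The Torsion of K\"ahler Formality}\label{sec:torsion}
Let $X$ be a compact connected K\"ahler manifold of complex dimension $n$, and $L$ the product with the K\"ahler form. A semisimple complex local system $(V,D)$ carries a harmonic metric \cite{corlette}. This gives an adjoint $D^*$ and a second differential $D^c$ on $\Omega^\bullet(X;V)$ with the following properties \cite[Sections 1 and 2]{simpson}.
\begin{itemize}
\item $D^c$ satisfies the Leibniz rule for tensor products, and equals $\bar\partial-\partial$ on scalar forms.
\item $D^c$ anticommutes with $D$ and $D^*$, and has the same Laplacian $\Delta$ as $D$. The commutator $[L,D^*]$ is a constant multiple of $D^c$.
\item Morphisms of semisimple local systems commute with $D^c$ and $D^*$. In particular, these operators do not depend on the harmonic metric.
\end{itemize}
We identify $H^\bullet(X;V)$ with the harmonic forms, with the inclusion $\iota$ and the projection $p$. Put $\h=D^*\Delta^{-1}(1-\iota p)$, so that $D\h+\h D=1-\iota p$. The above properties give
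\begin{equation}\label{eq:ddc}
\Ker D^c=H^\bullet(X;V)\oplus\Imag D^c,\qquad p(\Imag D^c)=0,\qquad\h(\Ker D^c)\subset\Imag D^c.
\end{equation}
The next two lemmas recall the Kuranishi construction in this setting; compare \cite{gm}.

\begin{lemma}\label{lem:kur}
Let $\bigoplus_{k\geq0}R_k$ be a graded algebra in semisimple local systems, and $\theta\in H^1(X;R_1)$ a class whose cup square vanishes. Define $\alpha_k\in\Omega^1(X;R_k)$ by
\[
\alpha_1=\theta,\qquad\alpha_k=-\h\beta_k,\qquad\beta_k=\sum_{0<i<k}\alpha_i\alpha_{k-i}.
\]
Then $\alpha_k$ is $D^c$-exact for $k\geq2$, and $D\alpha_k+\beta_k=0$ for all $k$.
\end{lemma}
\noindent Proof. We use induction on $k$. The form $\beta_2$ is $D^c$-closed with $p\beta_2=0$, so it is $D^c$-exact. For $k\geq3$, each term of $\beta_k$ is the product of a $D^c$-closed form and a $D^c$-exact one. Hence $p\beta_k=0$ and $\alpha_k\in\Imag D^c$ by \eqref{eq:ddc}. Moreover, $D\beta_k=\sum_i(\alpha_i\beta_{k-i}-\beta_i\alpha_{k-i})=0$, so $\beta_k=D\h\beta_k$.\qed\\

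Now let $\theta\in H^1(X;\End V)$ satisfy $\theta^2=0$, and take $R_k=\End V$. Put $\alpha(t)=\sum_kt^k\alpha_k$ and $\iota_t=(1+\h\alpha(t))^{-1}\iota$. For small $t\in\C$, these series converge in a fixed high Sobolev norm by the implicit function theorem. As $\h$ gains one derivative, the equations $\alpha(t)=t\theta-\h(\alpha(t)^2)$ and $\iota_t=\iota-\h\alpha(t)\iota_t$ show that they are holomorphic families of smooth forms. The connection $D_t=D+\alpha(t)$ is flat; call its local system $V_t$.

\begin{lemma}\label{lem:qis}
For small $t$, the map $\iota_t\colon(H^\bullet(X;V),t\theta)\to(\Omega^\bullet(X;V),D_t)$ is a quasi-isomorphism, and its image lies in $\Ker D^*$.
\end{lemma}
\noindent Proof. By the homological perturbation lemma, $\iota_t$ is a quasi-isomorphism for the differential $p\,\alpha(t)\iota_t$ on its source. By \eqref{eq:ddc}, $\iota_t-\iota$ takes $D^c$-exact values, and $\alpha(t)-t\theta$ is $D^c$-exact as well. So this differential is $t\,p\,\theta\iota$. The last claim holds because $D^*\iota=D^*\h=0$.\qed\\

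If $\theta$ strictly raises a finite filtration of $V$ by local subsystems, all the series terminate, and the lemma holds at $t=1$.

Fix a cell decomposition of $X$ which is subdivided by a smooth triangulation, and fix lifts of its cells to the universal cover. The graded vector space $C^\bullet(X;V_t)$ is then a sum of copies of the fibre of $V$ at the base point, and only its differential depends on $t$.

\begin{definition}
Let $\phi_t\colon(H^\bullet(X;V),t\theta)\to C^\bullet(X;V_t)$ be $\iota_t$ followed by integration over the cells. It induces an isomorphism between the determinant lines of the two complexes. In bases independent of $t$, this isomorphism is a number $\tau(t)\neq0$.
\end{definition}

Up to sign and inversion, $\tau(t)$ is the torsion of the mapping cone of $\phi_t$, so it is holomorphic in $t$.

\begin{theorem}\label{thm:torsion}
There is a linear form $\ell$ on $H^1(X;\C)$ such that $\tau(t)=\tau(0)\exp\big(t\,\ell(\tr\theta)\big)$ for all $V$ and $\theta$.
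\end{theorem}

We recall the result that we need. Consider a flat connection on a Hermitian bundle, and a number $\epsilon>0$ outside the spectrum of its Laplacian. The eigenforms with eigenvalues below $\epsilon$ span a finite-dimensional complex computing the cohomology, which gives a norm $|\cdot|_{L^2}$ on $\det H^\bullet$. Let $\zeta_q$ be the zeta function of the remaining eigenvalues on $q$-forms. The \textit{Ray--Singer norm} is defined by
\[
\|\cdot\|_{\mathrm{RS}}^2=|\cdot|^2_{L^2}\cdot T,\qquad T=\exp\Big(-\sum_q(-1)^qq\,\zeta_q'(0)\Big).
\]

\begin{theorem}[\cite{bz}, Theorem 0.2]\label{thm:bz}
If the induced metric on the determinant bundle is flat, the Ray--Singer norm equals the Reidemeister norm, that is, the norm induced from the cellular cochain complex by this flat metric.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{thm:torsion}.} Assume first that $\det V$ is trivial and $\tr\theta=0$. The harmonic metric is then constant on $\det V$. Since $\tr\beta_k=0$ and the trace commutes with $\h$, we have $\tr\alpha(t)=0$. Hence Theorem \ref{thm:bz} applies to every $D_t$, with the harmonic metric of $D$ kept fixed.

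\underline{Step 1: separating $t$ from $\bar t$.} For small $t,s\in\C$, put $D_s^\dagger=(D_{\bar s})^*$ and
\[
\Delta_{t,s}=D_tD_s^\dagger+D_s^\dagger D_t.
\]
This is a holomorphic family of elliptic operators differing from $\Delta$ by small terms of order at most one, and $\Delta_{t,\bar t}$ is the Laplacian of $D_t$. Take $2\epsilon$ smaller than the positive eigenvalues of $\Delta$. The spectrum of $\Delta_{t,s}$ then lies in $\{|\lambda|<\epsilon\}\cup\{\mathrm{Re}\,\lambda>\epsilon\}$. Let $p_{t,s}$ be the spectral projection for the first part. Define $\zeta_q$ and $T(t,s)$ by the second part, counting algebraic multiplicities. Both $p_{t,s}$ and $T(t,s)$ are holomorphic in $(t,s)$, the latter because zeta-regularised determinants with a fixed spectral cut are holomorphic in holomorphic families \cite{seeley,kovi}.

Take a homogeneous orthonormal basis $(x_i)$ of $H^\bullet(X;V)$. Let $\Gamma(t,s)$ be the alternating product, over the degrees, of the determinants of the matrices
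\[
\big(p_{t,s}\,\iota_tx_i,\;\iota_{\bar s}x_j\big)_{L^2},
\]
where the inner product is antilinear in the second entry. This is holomorphic too. The projection $p_{t,\bar t}$ is orthogonal, and $p_{t,\bar t}\,\iota_t$ is an isomorphism of complexes onto its image, as it is so at $t=0$. Therefore, the element of $\det H^\bullet(X;V_t)$ obtained from $(x_i)$ through $\iota_t$ has the squared Ray--Singer norm $\Gamma(t,\bar t)T(t,\bar t)$. Its squared Reidemeister norm is $\kappa|\tau(t)|^2$ for a constant $\kappa>0$. A holomorphic function of $(t,s)$ is determined by its values on $s=\bar t$, so Theorem \ref{thm:bz} gives
\begin{equation}\label{eq:polar}
\kappa\,\tau(t)\,\overline{\tau(\bar s)}=\Gamma(t,s)\,T(t,s).
\end{equation}

\underline{Step 2: $\Gamma(t,0)=1$.} By Lemma \ref{lem:qis}, $D^*$ kills both $\iota_tx$ and $D_t\iota_tx=\iota_t(t\theta x)$. Hence $\Delta_{t,0}\,\iota_t=0$ and $p_{t,0}\,\iota_t=\iota_t$. The matrix entries are therefore $(\iota_tx_i,x_j)_{L^2}=\delta_{ij}$.

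\underline{Step 3: $T(t,0)=1$.} The operator $L$ commutes with $D_t$. So $[L,\Delta_{t,0}]$ is a constant multiple of
\[
D_tD^c+D^cD_t=(D^c\alpha(t))\wedge\,\cdot\;=0 .
\]
Thus the isomorphism $L^{n-q}$ from $q$-forms to $(2n-q)$-forms commutes with $\Delta_{t,0}$, and $\zeta_q=\zeta_{2n-q}$. Next, the generalised eigenspace of a non-zero eigenvalue is a finite-dimensional complex under $D_t$, contracted by $D^*\Delta_{t,0}^{-1}$. Hence $\sum_q(-1)^q\zeta_q=0$. Together these give $\sum_q(-1)^qq\,\zeta_q=n\sum_q(-1)^q\zeta_q=0$.

Setting $s=0$ in \eqref{eq:polar}, we conclude that $\tau$ is constant.

\underline{Step 4: the general case.} The series $J(V,\theta)=\log(\tau(t)/\tau(0))$ is additive under direct sums and vanishes for $\theta=0$. Applying the above to $(V,\theta)\oplus(\det V^*,0)\oplus(\C,-\tr\theta)$ gives $J(V,\theta)=-J(\C,-\tr\theta)$. Applying it to three trivial line bundles shows that $\eta\mapsto J(\C,\eta)$ is additive on $H^1(X;\C)$. The coefficient of $t^k$ in $J(\C,\eta)$ is also homogeneous of degree $k$ in $\eta$. So it vanishes for $k\geq2$, and is a linear form $\ell$ for $k=1$.\qed

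\begin{remark}
Formality alone does not imply the theorem. For the circle, the analogous complexes are $\C\xrightarrow{t}\C$ and $\C\xrightarrow{e^t-1}\C$. The logarithm of the determinant is then, up to sign and a linear term, $\log\frac{e^t-1}{t}$. This is the series which appears in the KV equations of \cite{akkn}.
\end{remark}

\section{The Harmonic Expansion}\label{sec:exp}
From now on $\K=\C$, and $\Sigma$ carries a complex structure and a K\"ahler metric. Fix a semisimple representation $W$ with distinct simple constituents $W_i$ of ranks $r_i$. Put $S=\C\pi/I_W=\prod_i\End W_i$. A finite-dimensional $S$-bimodule gives a semisimple local system by conjugation.

\begin{definition}\
\begin{itemize}
\item $H_q$ is the $S$-bimodule representing the functor $N\mapsto H^q(\Sigma;N)$ on the semisimple category of such bimodules. In particular, $H_0=S$.
\item $\Pi$ is the quotient of the tensor algebra $T_S(H_1)$ by the ideal generated by the image of the map $H_2\to H_1\otimes_SH_1$ dual to the cup product. It is graded, and $\hat\Pi$ is its completion. The tautological class $\vartheta\in H^1(\Sigma;\Pi_1)$ satisfies $\vartheta^2=0$.
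\item For a $\Pi$-bimodule $N$, let $N_S$ be the underlying $S$-bimodule. We denote by $Q$ the complex with $Q_q=\Pi\otimes_SH_q\otimes_S\Pi$ and $\Hom(Q,N)=(H^\bullet(\Sigma;N_S),[\vartheta,\cdot\,])$.
\end{itemize}
\end{definition}

A finite-dimensional $\Pi$-module is a pair $(M,\theta)$ of an $S$-module $M=\bigoplus_iW_i\otimes\C^{d_i}$ and a class $\theta\in H^1(\Sigma;\End M)$ with $\theta^2=0$. In a symplectic basis of $\bigoplus_{i,j}H^1(\Sigma;\Hom(W_i,W_j))$, this equation reads $\sum_x[x,x^*]=0$. So $\Pi$ is Morita equivalent to the preprojective algebra of a quiver whose double has
\begin{equation}\label{eq:arrows}
\dim H^1(\Sigma;\Hom(W_i,W_j))=(2g-2)r_ir_j+2\delta_{ij}
\end{equation}
arrows from $i$ to $j$. This quiver is connected and is not Dynkin. By \cite{ee}, its preprojective algebra is Koszul with Hilbert series $(1-Ct+t^2)^{-1}$, where $C$ is the matrix \eqref{eq:arrows}. Hence $Q$, which is the Koszul complex, is a graded resolution of $\Pi$.

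Let $\alpha=\sum_k\alpha_k$ be the form given by Lemma \ref{lem:kur} for $\Pi$ and $\vartheta$. For a nilpotent $\Pi$-module $M$, let $\Mon(M)$ be the monodromy representation of the flat connection $D+\alpha$ on the bundle defined by $M$. It is natural in $M$ and has the same underlying vector space, so it is the restriction along an algebra map
\[
\hol\colon\C\pi\longrightarrow\hat\Pi,
\]
which we call the \textit{harmonic expansion}.

Let $N$ be a finite-dimensional nilpotent $\Pi$-bimodule. As $\h$ commutes with morphisms, the form attached to $[\vartheta,\cdot\,]\in H^1(\Sigma;\End N_S)$ is $[\alpha,\cdot\,]$. Its monodromy is conjugation through $\hol$. Lemma \ref{lem:qis} at $t=1$ and integration thus give a quasi-isomorphism, natural in $N$,
\begin{equation}\label{eq:phiN}
\phi_N\colon\Hom(Q,N)\longrightarrow\Hom(P,N).
\end{equation}
The following is a form of the results of \cite{gm,simpson}.

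\begin{proposition}\label{prop:hol}
The map $\hol$ induces an isomorphism of filtered algebras $B_W\cong\hat\Pi$. The resulting gradings on the algebras $B_{V_m}$ are compatible with the projections and with the coproduct.
\end{proposition}
\noindent Proof. Taking $N=\Hom(M,M')$ in \eqref{eq:phiN}, we see that $\Ext^q_\Pi(M,M')$ and $\Ext^q_\pi(\Mon M,\Mon M')$ have equal dimensions. The functor $\Mon$ is exact and faithful, so it is full by the case $q=0$. It is then injective on $\Ext^1$, and so bijective by the case $q=1$. By induction on length, it is an equivalence onto the category of iterated extensions of the $W_i$. Taking endomorphisms of the forgetful functors gives $B_W\cong\hat\Pi$. Both filtrations are by the powers of the radical.

Twisting by the automorphism $\lambda^{\deg}$, for $\lambda\in\C^\times$, takes $\Mon(M,\theta)$ to $\Mon(M,\lambda\theta)$. This description does not involve $W$, which gives the compatibility with the projections. The recursion of Lemma \ref{lem:kur} for $\theta\otimes1+1\otimes\theta'$ is solved by $\alpha\otimes1+1\otimes\alpha'$, since the two summands anticommute. So $\Mon$ respects tensor products, and $\lambda^{\deg}$ respects the coproduct.\qed

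\begin{remark}\label{rem:canonical}
For $k\geq2$, $\alpha_k$ is the only $D^c$-exact solution of $D\alpha_k=-\beta_k$, because a section killed by $DD^c$ is harmonic. Hence $\hol$ depends only on the complex structure and the base point. For $W=\C$ it is, up to sign conventions, the harmonic Magnus expansion of \cite{kawazumi} taken modulo the symplectic form.
\end{remark}

Let $Z_d$ be the scheme of representations of the preprojective algebra with dimension vector $d\neq0$.

\begin{lemma}\label{lem:sep}
The scheme $Z_d$ is reduced and irreducible, its general point is simple, and it contains infinitely many simple modules up to isomorphism. The traces of finite-dimensional $\Pi$-modules separate the points of $|\Pi|$.
\end{lemma}
\noindent Proof. By \eqref{eq:arrows}, the Tits form of the quiver is $1-\mathsf p(d)$, where $\mathsf p(d)=1+(g-1)(\sum_id_ir_i)^2$. Every $d$ lies in the fundamental region, so it is a root. If $d=d^{(1)}+\dots+d^{(k)}$ with $k\geq2$ non-zero terms, then
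\[
\mathsf p(d)-\sum_j\mathsf p(d^{(j)})\geq(g-1)k(k-1)-(k-1)>0.
\]
Under these two conditions, Theorem 1.2 of \cite{cb} states that $Z_d$ is reduced, irreducible and generically simple, of dimension $\sum_id_i^2-1+2\mathsf p(d)$. This exceeds the dimension of any orbit.

For the last claim, we pass to the preprojective algebra. By rescaling the arrows, it suffices to treat a homogeneous $a$ whose traces all vanish. Degree $0$ is clear. Otherwise, lift $a$ to a combination $\tilde a$ of cycles in the double quiver, and take all $d_i\geq\deg a$. As $Z_d$ is reduced, $\tr\tilde a=\sum_i\tr(f_i\omega_i)$, where $\omega_i$ is the relation at $i$ and $f_i$ is a matrix-valued polynomial. By averaging, we may take $f_i$ equivariant. It is then a combination of closed paths at $i$ multiplied by products of traces of cycles \cite{lp}. In degrees at most $\min_id_i$, traces of cycles satisfy no polynomial relation, by Schur--Weyl duality. Comparing the terms with a single trace, we find that $\tilde a$ is a combination of elements $|w\omega_i|$. Hence $a=0$.\qed

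\section{The Formality on a Closed Surface}\label{sec:closed}

\begin{theorem}\label{thm:main}
Over any field of characteristic zero, the Goldman--Turaev Lie bialgebra of $\Sigma$ is formal at every semisimple representation $V$. Over $\C$, the harmonic expansions of any complex structure give a formality isomorphism.
\end{theorem}

We identify $B=B_W$ with $\hat\Pi$ by $\hol$, and treat $\sigma$ and the divergence separately. A derivation from $\C\pi$ to $B$, or to a finite-dimensional $B$-bimodule, extends continuously to $B$. As $S$ is semisimple, it is the sum of an inner derivation and an $S$-linear one.

\begin{lemma}\label{lem:pairing}
Let $N$ be a finite-dimensional $B$-bimodule, and let $u\colon B\to N$ and $v\colon B\to N^*$ be $S$-linear derivations. Up to a universal sign, $\langle u,v\rangle=\int_\Sigma u(\vartheta)\wedge v(\vartheta)$, where the coefficients are contracted.
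\end{lemma}
\noindent Proof. Apply the algebra map $1+\varepsilon u\colon B\to B\oplus\varepsilon N$, where $\varepsilon^2=0$, to the connection $D+\alpha$. We find that $D+\alpha+\varepsilon u(\alpha)$ has the monodromy $\gamma\mapsto\gamma+\varepsilon u(\gamma)$. So, up to a universal sign, $u(\alpha)$ is a de Rham representative of the class of $u$, and likewise for $v$. Being $S$-bimodule maps, $u$ and $v$ commute with $D^c$. Hence $u(\alpha)$ and $v(\alpha)$ differ from the $D^c$-closed forms $u(\vartheta)$ and $v(\vartheta)$ by $D^c$-exact forms. These do not contribute to the integral, by Stokes' theorem.\qed

\begin{proposition}\label{prop:sigma}
There is a linear map $\sigma_0$ of degree $-2$ from $|\Pi|$ to the $S$-linear derivations of $\Pi$ such that
\begin{equation}\label{eq:ham}
\langle\sigma_0(a),v\rangle=v(a)(1)
\end{equation}
for all derivations $v\colon B\to(\Pi/\Pi_{\geq n})^*$ and all $n$. Extend it to $|B|$ by continuity. Then \eqref{eq:ham} characterises $\sigma_0(a)$ among the derivations of $B$ up to inner ones. In particular, $\sigma(a)-\sigma_0(a)$ is inner for every free loop $a$.
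\end{proposition}
\noindent Proof. Put $N=\Pi/\Pi_{\geq n}$, and give $\Pi_k^*$ the degree $-k$. The spaces $H^1(\Sigma;N)$ and $H^1(\Sigma;N^*)$ consist of $S$-linear derivations modulo inner ones, so they are graded. Their pairing is perfect by Poincar\'e duality. By Lemma \ref{lem:pairing}, it pairs degree $k$ with degree $-k-2$ only.

For $a$ of degree $d$, the functional $v\mapsto v(a)(1)$ kills inner derivations and is supported in degree $-d$. It is therefore represented by a derivation $\Pi\to N$ of degree $d-2$, unique up to inner ones. If $n>d$, such derivations are the same as derivations $\Pi\to\Pi$ of degree $d-2$, since $\Pi$ is quadratic, and the defining condition does not depend on $n$. Choosing representatives on a homogeneous basis of $|\Pi|$ defines $\sigma_0$. The uniqueness follows degree by degree, and the last claim follows from Lemma \ref{lem:dual}.\qed\\

Let $\hat P$ and $\hat Q$ be the complexes of $B$-bimodules induced from $P$ and $Q$. The next statement plays the role of the second KV equation.

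\begin{proposition}\label{prop:kv2}
The complex $\hat P$ is a resolution of $B$, and $\Div_{\hat P}(u)\equiv\Div_{\hat Q}(u)$ for every $S$-linear derivation $u$ of $B$.
\end{proposition}
\noindent Proof. By the Yoneda lemma, the maps \eqref{eq:phiN} come from a chain map $\phi\colon\hat P\to\hat Q$. It respects the augmentations, because $[\alpha,1]=0$. Let $(C,d)$ be its cone, a complex of finitely generated projective modules over $\Lambda=B\otimes B^{\mathrm{op}}$. Write $d=d_0+d_+$, where $d_0$ has coefficients in $\Lambda_0=S\otimes S^{\mathrm{op}}$ and $d_+$ has coefficients of positive degree. The map $\phi_N$ is a quasi-isomorphism for every finite-dimensional module $N$ over the semisimple algebra $\Lambda_0$. So $d_0$ has a contraction $k_0$ defined over $\Lambda_0$, with $k_0^2=0$. Then $k=(1+k_0d_+)^{-1}k_0$ contracts $d$, which proves the first claim.

Define the \textit{Jacobian}
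\[
\mathsf j=\Str\log(1+k_0d_+)\in|B|\otimes|B|.
\]
Choose lifts of $u$ to $\hat P$ and $\hat Q$. They commute with $\phi$ up to a bimodule homotopy, since $\hat Q$ is a resolution. They therefore assemble into a triangular lift $u^\sharp+U$ on $C$, with $\Str U=\Div_{\hat Q}(u)-\Div_{\hat P}(u)$. The operator $u^\sharp$ commutes with $k_0$ and $d_0$, and $[u^\sharp,d]=dU-Ud$. Hence
\begin{equation}\label{eq:jac}
u(\mathsf j)=\Str\big(k\,[u^\sharp,d]\big)=\Str\big((kd+dk)U\big)=\Div_{\hat Q}(u)-\Div_{\hat P}(u).
\end{equation}

We now compute $\mathsf j$. Let $(M,\theta)$ and $(M',\theta')$ be finite-dimensional $\Pi$-modules, not necessarily nilpotent. Put $N=\Hom(M',M)$ and $\theta_N=[\vartheta,\cdot\,]\in H^1(\Sigma;\End N_S)$. Let $\Lambda$ act on $N[[t]]$, with a factor $t^i$ in degree $i$. Then $\Hom(\phi,N[[t]])$ is the Taylor series of the map $\phi_t$ of Section \ref{sec:torsion} for $(N_S,\theta_N)$, since the same recursions define both.

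For a family $d_t$ of acyclic differentials with contractions $k_t$, the logarithmic derivative of the torsion is $\pm\Str(k_t\dot d_t)$. As in \eqref{eq:jac}, this is also the derivative in $t$ of the trace of $\mathsf j$ on $N[[t]]$. Writing $\mathsf j_i$ for the homogeneous components, Theorem \ref{thm:torsion} now gives, with a universal sign,
\[
\pm\sum_it^i(\tr_M\otimes\tr_{M'})(\mathsf j_i)=\log\frac{\tau(t)}{\tau(0)}=t\big(\ell(\tr\theta)\dim M'-\dim M\,\ell(\tr\theta')\big).
\]
Let $c\in|\Pi|$ be obtained by applying $\ell$ to the image of $\vartheta$ in $H^1(\Sigma;\C)\otimes|\Pi|$. Then $\ell(\tr\theta)=\tr_M(c)$, and Lemma \ref{lem:sep} yields
\[
\mathsf j=\pm(c\otimes|1|-|1|\otimes c).
\]
Thus $u(\mathsf j)\equiv0$, and \eqref{eq:jac} proves the claim.\qed\\

\noindent\textbf{Proof of Theorem \ref{thm:main}.} By Lemma \ref{lem:descent}, we may work over $\C$. Proposition \ref{prop:hol} gives compatible gradings on the $B_{V_m}$ which split the filtrations and respect the coproduct. It remains to show, for each $W$, that the two operations extend to maps on $\mathfrak g(B)$ homogeneous of degree $-2$.

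Let $a$ and $b$ be free loops. Inner derivations act trivially on $|B|$, so Proposition \ref{prop:sigma} gives $[a,b]=\sigma_0(a)(b)$ in $|B|$. This expression is continuous and homogeneous of degree $-2$. For the cobracket, the computation for inner derivations in Lemma \ref{lem:div} is equally valid on $\hat P$. That lemma and Propositions \ref{prop:sigma} and \ref{prop:kv2} give
\begin{equation}\label{eq:final}
-\delta(a)\equiv\Div_{\hat P}(\sigma(a))\equiv\Div_{\hat P}(\sigma_0(a))\equiv\Div_{\hat Q}(\sigma_0(a)).
\end{equation}
The resolution $Q$ is graded, so a homogeneous derivation has a homogeneous lift, and $\Div_{\hat Q}$ preserves degrees. Hence the last expression is also continuous and homogeneous of degree $-2$.\qed

\section{The Automorphism Group}\label{sec:aut}
We continue to work over $\C$. A \textit{positive Hopf derivation} is a derivation and coderivation $f$ of $\widehat{\C\pi}_V$ which strictly raises the filtration of each $B_{V_m}$. By Proposition \ref{prop:kv2}, it has a divergence $\Div_{\hat P}(f)$ over each $B_{V_m}$. Let $\mathfrak{kv}_V$ be the space of those $f$ with $\Div_{\hat P}(f)\equiv0$ for all $m$. It is a Lie algebra by \eqref{eq:cocycle}.

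\begin{theorem}\label{thm:aut}
Every positive Hopf derivation preserves the Goldman bracket, and it preserves the Turaev cobracket if and only if it lies in $\mathfrak{kv}_V$. Hence the formality isomorphisms at $V$ form a torsor over $\exp(\mathfrak{kv}_V)$.
\end{theorem}

For $V=\C$, this is the criterion established in the proof of Theorem 6.2 of \cite{toyo}. We follow the plan of that proof, replacing its combinatorial lemmas by a geometric one.

\begin{lemma}\label{lem:inv}
Let $F\in|\Pi|\otimes|\Pi|$ be homogeneous of positive degree. If $\sigma_0(a)F\equiv0$ for all $a\in|\Pi|$, then $F\equiv0$.
\end{lemma}
\noindent Proof. Consider quadruples $(M_1,\dots,M_4)$ in a product $Z$ of four varieties $Z_d$. Put $t_i=\tr_{M_i}/\dim M_i$ and $\bar F=((t_1-t_2)\otimes(t_3-t_4))(F)$. By Lemma \ref{lem:sep}, at a general point of $Z$ the $M_i$ are simple and pairwise non-isomorphic, so $\Pi\to R=\prod_i\End M_i$ is surjective. Tangent vectors are $S$-linear derivations $v\colon\Pi\to R$, and those along the orbit are the inner ones. The quotient $H^1(\Hom(Q,R))$ carries the pairing $\int_\Sigma\tr(u(\vartheta)\wedge v(\vartheta))$, which is non-degenerate by Poincar\'e duality.

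Compose $v$ with the map $R\to\Pi^*$ given by the trace, and apply \eqref{eq:ham} and Lemma \ref{lem:pairing} to each homogeneous component. We find that $\sigma_0(a)$ pairs with $v$ to $\pm\tr v(a)$. Suppose this vanishes for all $a$. Then $v(\Ker(\Pi\to R))$ is an ideal of $R$ on which the trace vanishes, so it is zero. Thus $v$ factors through $R$ and is inner. It follows that the $\sigma_0(a)$ and the orbit span the tangent space.

The hypothesis now gives $d\bar F=0$ at a general point. As $Z$ is irreducible and $\bar F$ is homogeneous of positive degree, $\bar F=0$. By Lemma \ref{lem:sep}, the functionals $t_1-t_2$ separate the points of $\mathfrak g(\Pi)$, so $F\equiv0$.\qed\\

\noindent\textbf{Proof of Theorem \ref{thm:aut}.} Let $f$ be a positive Hopf derivation, and put $G=\exp(sf)$ for $s\in\C$. This is an automorphism of the relative completion $\mathcal G$, the pro-algebraic group dual to $\widehat{\C\pi}_V$. Representations of $\mathcal G$ are closed under extensions among those of $\pi$. So $H^q(\mathcal G;N)\to H^q(\pi;N)$ is bijective for $q=1$ and injective for $q=2$. In particular, $H^2(\mathcal G;\C)$ is a line spanned by a product of classes in $H^1(\Sigma;\C)$, and $G$ acts trivially on it. The naturality of the cup product gives $\langle u\circ G,v\circ G\rangle=\langle u,v\rangle$.

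Fix $B=B_{V_m}$. By the characterisation \eqref{eq:ham}, $G\sigma_0(a)G^{-1}-\sigma_0(Ga)$ is inner, and hence so is $[f,\sigma_0(a)]-\sigma_0(fa)$. Thus $f$ preserves the bracket. By \eqref{eq:cocycle} and \eqref{eq:final},
\[
f(\delta a)-\delta(fa)\equiv-\sigma_0(a)\big(\Div_{\hat P}(f)\big).
\]
Up to an inner derivation, $f$ is $S$-linear of positive degree. So, by Proposition \ref{prop:kv2}, the class of $\Div_{\hat P}(f)$ has only components of positive degree. By Lemma \ref{lem:inv}, the right-hand side vanishes for all $a$ exactly when $\Div_{\hat P}(f)\equiv0$.

Finally, formality isomorphisms exist by Theorem \ref{thm:main}, and any two differ by the exponential of a unique positive Hopf derivation preserving both operations.\qed

\end{document}
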